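\documentclass[a4paper, 12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Everywhere discontinuous pseudo-holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We construct a $W^{1,2}$-map from a flat $4$-torus into a smooth closed almost K\"ahler manifold which solves the Cauchy--Riemann equation
$$
du\circ J_0=J(u)\circ du
$$
almost everywhere and is discontinuous at every point. The target can be taken arbitrarily $C^\infty$-close to a projective K\"ahler manifold, and the torus can be replaced by any compact K\"ahler surface. We also show that the tangent maps of this solution are non-unique on a dense set.
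\end{abstract}

\section{Introduction}

Let $(X,J_X)$ and $(N,J_N)$ be smooth compact almost complex manifolds, with $X$ of real dimension $2d$. We fix Riemannian metrics on them and embed $N$ isometrically in a Euclidean space.

\begin{defn}
A map $u\in W^{1,2}(X,N)$ is weakly holomorphic if $du\circ J_X=J_N\circ du$ almost everywhere. It is locally approximable if, on every coordinate ball, it is a strong $W^{1,2}$-limit of smooth maps into $N$.
\end{defn}

The pair $(J_N,\Omega)$ is an almost K\"ahler structure if $\Omega$ is a closed $2$-form and $\Omega(\cdot,J_N\cdot)$ is a Riemannian metric. The singular set of $u$ is the complement of the largest open set on which $u$ has a smooth representative.

For $d=1$ weakly holomorphic maps are smooth. For $d\geq 2$ the projection $\C^2\to\CP^1$ and other meromorphic maps show that singularities of real codimension four occur. The introduction of Rivi\`ere and Tian \cite{RT09} records the conjecture that nothing worse happens, namely that the singular set of a weakly holomorphic map has finite $\Haus^{2d-4}$-measure. The question comes from gauge theory. Weakly holomorphic maps into Grassmannians describe the destabilizing subbundles in the work of Uhlenbeck and Yau \cite{UY} and in its almost complex version by de Bartolomeis and Tian \cite{dBT}.

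Positive results use one of two additional hypotheses. The first is analyticity. A weakly holomorphic map from a complex manifold into a projective manifold is meromorphic \cite{UY}. Caniato \cite{Ca} recently proved sharp partial regularity for maps from real-analytic almost complex domains into projective varieties.

The second hypothesis is local approximability. When the target is symplectic it yields an almost monotonicity formula for the energy, and hence partial regularity (see \cite{RT04}, \cite{Wa}, \cite{CR}). Pumberger and Rivi\`ere \cite{PR} study the convergence of the energy ratios and the uniqueness of tangent maps in this class. For projective targets, Rivi\`ere and Tian \cite{RT04} proved that the singularities of such maps are isolated when $d=2$, and Caniato and Rivi\`ere \cite{CR} proved that their tangent maps are unique in every dimension.

This leaves the question whether, for smooth structures, the equation by itself forces any regularity. For harmonic maps it does not, by Rivi\`ere's everywhere discontinuous examples \cite{Ri}. The Cauchy--Riemann system is much more rigid. It is overdetermined, and a weak solution is smooth along almost every leaf of any smooth foliation by holomorphic curves. We prove that the answer is nevertheless negative.

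\begin{thm}\label{main}
Let $(X,J_X,\omega_X)$ be a compact K\"ahler surface, for example a flat torus, and let $N=X\times\CP^3$. Every $C^\infty$-neighborhood of the product K\"ahler structure of $N$ contains a smooth almost K\"ahler structure $(J,\Omega)$ with the following property. There is a weakly holomorphic map
$$
u=(\mathrm{id},U)\in W^{1,2}\big((X,J_X),(N,J)\big)
$$
such that the essential oscillation of $U$ on every non-empty open subset of $X$ equals the diameter of $\CP^3$. In particular, every representative of $u$ is discontinuous at every point.
\end{thm}

Composing $u$ with a projection $X\times X'\to X$ gives examples in every complex dimension $d\geq 2$. So the codimension four conjecture, stated for all weakly holomorphic maps, fails in the strongest possible way. When $X$ is projective, the theorem also shows that the regularity theorems of \cite{UY} and \cite{Ca} do not survive a smooth small deformation of the target.

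\begin{cor}\label{harm}
The map $u$ is weakly harmonic. On no open set is it stationary or locally approximable.
\end{cor}

The blow-up analysis fails as well. A strong tangent map to $u$ at $z_0$ is a strong $W^{1,2}(B_1)$-limit of the maps $u(\exp_{z_0}(r_k\,\cdot))$, for some sequence $r_k\to0$.

\begin{thm}\label{tangent}
At every point of a dense $G_\delta$-subset of $X$, the map $u$ has two different constant maps as strong tangent maps.
\end{thm}

We stress that $J$ is constructed together with $u$. Nothing is claimed about a prescribed $J$ or about locally approximable maps, and the uniqueness problem for tangent cones of higher-dimensional calibrated cycles is not addressed.

The proof has two parts. We first construct a compactly supported solution $f:\C^2\to\CP^1$ of an equation $\db f=a+bf$ with small smooth coefficients. Its poles lie on pieces of complex lines which have boundary. Each boundary circle is enclosed by new poles, at the price of new boundary circles along which the residues are exponentially smaller. This is repeated indefinitely, and the errors are small enough to be absorbed into $a$ and $b$. We then insert copies of $f$ into a dense set of balls, each taking values in a projective line of $\CP^3$. An insertion destroys the integrability that the next one needs. To continue, we solve the equation with two different pairs $(a,b)$ and use them in different parts of $\CP^3$, so that an integrable family of lines always remains.

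Several ideas are borrowed. The dense insertion of singularities of small energy is from \cite{Ri}. The use of infinitely many poles to make a meromorphic function vanish beyond a curve goes back to Wolff \cite{Wo}. Absorbing rapidly decaying errors into smooth coefficients is the device of Pli\'s \cite{Pl}. Passing from an inhomogeneous equation to a holomorphic graph is due to Gromov \cite{Gr}.

In section \ref{model} we construct $f$. In section \ref{general} we deduce theorem \ref{main}, and in section \ref{last} we prove corollary \ref{harm} and theorem \ref{tangent}.

\section{Proof of theorem \ref{main}: the model case}\label{model}

We identify $\CP^1$ with $\C\cup\{\infty\}$. For maps into $\CP^1$, the norm $|\nabla f|$ is taken in the round metric.

\begin{prop}\label{block}
Let $M\geq1$, $l\in\mathbf N$ and $\varepsilon\in(0,1)$. There are a map $f\in W^{1,2}_{\rm loc}(\C^2,\CP^1)$, smooth $(0,1)$-forms $a^1,b^1,a^2,b^2$ on $\C^2$, and an open set $G\subset\C^2$ of full measure such that:
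\begin{enumerate}
\item[(i)] $f$, $a^i$ and $b^i$ vanish outside a compact subset of $B_\varepsilon$, the $C^l$-norms of $a^i$ and $b^i$ are at most $\varepsilon$, and $\int|\nabla f|^2\leq\varepsilon$;
\item[(ii)] on $G$ the function $f$ is finite and smooth, and
\be\label{CR}
\db f=a^i+b^if\ ,\qquad i=1,2\ ;
\ee
\item[(iii)] every point of $G$ has a neighborhood on which one of the following holds:
\begin{enumerate}
\item[$(\alpha)$] $b^1=b^2$ and $\db b^1=0$,
\item[$(\beta)$] $|f|>M$, and $\db b^i=0$ for at least one $i$;
\end{enumerate}
\item[(iv)] every $w\in\C$ with $|w|\geq\varepsilon$ is a value of $f$ on $G$.
\end{enumerate}
\end{prop}

\subsection{Preliminaries}

Fix $M$ and put $\mu=2M$. In this section $C$ and $c$ are positive constants depending only on $M$, and the integer $n$ is large in terms of $M$. We write $\rho=n^{-10}$. We also fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

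\begin{defn}
An end $E$ of order $n$ consists of the following data.
\begin{itemize}
\item Coordinates $(\xi,\zeta)$, obtained from $(z_1,z_2)$ by a translation and possibly an interchange, a radius $R\in[\sqrt\rho,1]$, and a sign $\pm$. We put
$$
m=\lceil nR/\rho\rceil\ ,\quad \nu=(\zeta/R)^{\pm m}\ ,\quad s=\log(|\xi|/\rho)\ ,\quad t=\tfrac1n\log|\nu|\ .
$$
\item A quotient $r$ of polynomials of degree at most $n^6$ in each variable, which is holomorphic on $T^+=\{s<5,\ |t|<6\}$ and satisfies $|r|\leq e^{-\sqrt n}$ there.
\end{itemize}
The circle of $E$ is $\{\xi=0,\ |\zeta|=R\}$ and its tube is $T=\{s<4,\ |t|<5\}$. On $T$ we set
$$
\sigma_E=\chi(|\xi|/\rho)\,\one_{\{t<0\}}\,\frac r\xi\ .
$$
\end{defn}

The set $T^+$ lies within distance $200\rho$ of the circle. The function $\sigma_E$ has a pole along the part $t<0$ of the line $\xi=0$. It is discontinuous only on the compact set $\{|\xi|\leq2\rho,\ t=0\}\subset T$.

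Consider a function or form attached to an end of order $n$. We call it \emph{tame} on a set if its derivatives of order $j$ are bounded there by $C_jn^{C_j}$, for every $j\geq0$. We call it \emph{negligible} if they are bounded by $C_{j,k}n^{-k}$ for every $j,k\geq 0$. The constants may depend on $M$, but not on $n$ or on the end. The product of a tame and a negligible quantity is negligible. By Cauchy's estimates $r$ is negligible on $T$.

\subsection{Replacing an end by smaller ones}

\begin{lemma}\label{step}
Let $E$ be an end of order $n$. There are a function $f_E$ on $T$ and finitely many ends $E'$ of order $n^2$, whose tubes $T'$ have disjoint closures contained in $T$, with the following properties. Put $S=T\setminus\bigcup T'$.
\begin{enumerate}
\item[(a)] $f_E=\sigma_E$ outside a compact subset of $T$, and $f_E=\sigma_{E'}$ on each $T'$.
\item[(b)] The radii of the ends $E'$ have sum at most $n^2R$.
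\item[(c)] Near $S$, and outside a finite set, $f_E$ is a smooth map into $\CP^1$. Its poles lie on finitely many complex lines, and $\int_S|\nabla f_E|^2\leq Cn^{-4}R$.
\item[(d)] Near $S$ there are negligible $(0,1)$-forms $a^i,b^i$ for which $f_E$ satisfies (\ref{CR}) and (iii) wherever it is finite and smooth. The $b^i$ have compact support in $T\setminus\bigcup\overline{T'}$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof:}\\
We write $\rho'=\rho^2$ for the scale belonging to the order $n^2$.

\medskip\noindent\emph{Step 1: the new poles.} Put
$$
P=\frac1{1+(\xi/\rho)^n}\ ,\quad Q_+=\frac1{1+e^{-n}\nu}\ ,\quad Q_-=\frac1{1+e^{n}\nu}\ ,\quad Q=Q_+-Q_-\ .
$$
The poles of $P$ are $n$ lines $\xi=p$, contained in $\{s=0\}$. The poles of $Q_\pm$ are $m$ lines $\zeta=q$, contained in $\{t=\pm1\}$. All poles are simple with residues $O(\rho/n)$, and parallel polar lines are at least $c\rho/n$ apart. From the definitions,
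\be\label{near1}
\begin{aligned}
|1-P|&\leq2e^{ns}&&\text{for }s\leq-1\ ,\\
|1-Q_+|&\leq2e^{-n(1-t)}&&\text{for }t\leq\tfrac34\ ,\\
|Q_-|&\leq2e^{-n(1+t)}&&\text{for }t\geq-\tfrac34\ .
\end{aligned}
\ee
At distance at least $\rho'/100$ from its own poles, each of $P$, $Q$, $Q_+$ satisfies
\be\label{decay}
\begin{aligned}
|P|&\leq C\rho^{-1}\min(1,e^{-ns})\ ,\\
|Q|&\leq C\rho^{-1}\min(1,e^{-n(|t|-1)})\ ,\\
|Q_+|&\leq C\rho^{-1}\min(1,e^{-n(t-1)})\ .
\end{aligned}
\ee
Cauchy's estimates on discs of radius $c\rho'$ give the corresponding bounds for derivatives, with a loss of powers of $n$ only.

\medskip\noindent\emph{Step 2: definition of $f_E$.} We use the following fixed smooth cut-off functions with values in $[0,1]$.
\begin{itemize}
\item $\psi_0$ is a product of a function of $s$ and a function of $t$. It equals $1$ on $\{s\leq1,|t|\leq2\}$ and vanishes outside $\{s\leq\frac32,|t|\leq\frac52\}$.
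\item $\beta_0(t)$ equals $1$ for $t\leq-4$ and $0$ for $t\geq-\frac72$.
\item $\beta_1(t)$ equals $0$ for $t\leq-\frac12$ and $1$ for $t\geq-\frac14$.
\end{itemize}
With $p$ running over the poles of $P$ and $q$ over those of $Q$, set
\begin{align*}
\psi&=\psi_0+(1-\psi_0)\Big(\one_{\{|t|<3\}}\sum_p\chi\big(\tfrac{|\xi-p|}{\rho'}\big)+\one_{\{s<2\}}\sum_q\chi\big(\tfrac{|\zeta-q|}{\rho'}\big)\Big)\ ,\\
\tau&=\beta_0\,\chi\big(\tfrac{|\xi|}{\rho}\big)+(1-\beta_0)\,\one_{\{t<3\}}\,\chi\big(\tfrac{|\xi|}{\rho'}\big)\ ,\\
\Gamma&=1-\beta_1(1-Q_+)\ .
\end{align*}
The supports of the terms in the two sums overlap only where $\psi_0=1$, so $0\leq\psi\leq1$. We define
\be\label{fE}
f_E=\mu\psi PQ+\tau\Gamma\,\frac r\xi\ .
\ee
Then $f_E=\sigma_E$ outside the compact set $\{s\leq2,\ -4\leq t\leq3\}$.

The new ends $E'$ are the following.
$$
\begin{array}{l|l|l}
\text{circle}&(\xi',\zeta')&r'\\ \hline
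\xi=p,\ t=3\ \text{ or }\ \xi=p,\ t=-3&(\xi-p,\zeta)&\mu(\xi-p)PQ\\
\zeta=q,\ s=2&(\zeta-q,\xi)&\mu(\zeta-q)PQ\\
\xi=0,\ t=3&(\xi,\zeta)&Q_+r
\end{array}
$$
The signs are chosen so that $t'<0$ corresponds to $|t|<3$, $s<2$ and $t<3$ respectively.

These circles are at least $c\rho/n$ away from each other and from every polar line of $PQ$ not containing them. Since $\rho'\ll\rho/n$, the closed tubes are disjoint and lie in $T$. For the same reason $r'$ is holomorphic on $(T')^+$, and (\ref{decay}) gives $|r'|\leq e^{-n}$ there. As $m\leq2n^{11}$, the degrees of $r'$ are at most $n^{12}$. The new radii are $e^2\rho$ in the second row and lie in $[R/2,2R]$ in the other two. So they are at least $\rho=\sqrt{\rho'}$. They are at most $1$ provided $T$ lies in the unit ball, which we may assume, as this is the only case we shall use. Hence the $E'$ are ends of order $n^2$.

On $T'$ formula (\ref{fE}) reduces to $\sigma_{E'}$, which proves (a). The radii add up to at most $(2n+1)2R+2me^2\rho\leq CnR$, which proves (b). All discontinuities of $\psi$ and $\tau$ lie in compact subsets of the tubes $T'$. Near $S$ both functions are smooth and tame.

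\medskip\noindent\emph{Step 3: the local form of $f_E$.} Consider the disjoint open sets
\begin{align*}
D_0&=\{|\xi|<\rho',\ -\tfrac34<t<0\}\ ,\\
D_q&=\{|\zeta-q|<\rho',\ \tfrac12\rho'<|\xi|<3\rho'\}\ ,
\end{align*}
where now $q$ runs only over the poles of $Q_+$. They do not meet the closed tubes $\overline{T'}$. Put $\eta=\xi$ on $D_0$ and $\eta=\zeta-q$ on $D_q$. The \emph{core} of such a set $D$ is $D\cap\{|\eta|\leq\rho'/32\}$.

We claim that near a point $z\in S$ outside the cores,
\be\label{additive}
f_E=v+H\ ,
\ee
where $v$ is negligible and $H$ is the sum of an element of $\{0,\mu PQ\}$ and an element of $\{0,\ r/\xi,\ Q_+r/\xi\}$.

Look at the first term of (\ref{fE}). If $\psi$ is not identically $0$ or $1$ near $z$, then $z$ lies outside $\{s<1,|t|<2\}$ and is at least $\rho'$ away from all poles of $PQ$. By (\ref{decay}) the term is then negligible.

The second term is one of $0$, $r/\xi$, $Q_+r/\xi$ near $z$, except in two cases.
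\begin{itemize}
\item The function $\tau$ is not identically $0$ or $1$ near $z$. Then $|\xi|\geq\rho'$, so $r/\xi$ is negligible. Also $\Gamma$ is tame unless $|\zeta-q|\leq\rho'/32$ for a pole $q$ of $Q_+$. In that event $t$ is close to $1$, hence $\rho'\leq|\xi|\leq2\rho'$, and $z$ is in the core of $D_q$.
\item We have $\tau=1$ near $z$ and $-\frac12\leq t\leq-\frac14$. Then $\Gamma$ is tame, and $r/\xi$ is negligible unless $z$ is in the core of $D_0$.
\end{itemize}
This proves the claim.

On each $D$ we have $\psi=1$, and we can write
\be\label{mult}
f_E=v+\lambda H
\ee
with
$$
\begin{array}{llll}
v=\mu PQ\ ,&\lambda=\Gamma\ ,&H=r/\xi&\text{on }D_0\ ,\\[2pt]
v=-\mu PQ_-\ ,&\lambda=P+\tau r/(\mu\xi)\ ,&H=\mu Q_+&\text{on }D_q\ .
\end{array}
$$
Here $v$ is holomorphic. By (\ref{near1}), the function $\lambda-1$ is negligible, and so are $v-\mu$ on $D_0$ and $v$ on $D_q$.

Outside its core, $f_E$ is tame on $D$ and satisfies
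\be\label{large}
|f_E|>M\ .
\ee
Indeed, on this part of $D_0$ the difference $f_E-\mu$ is negligible, while on $D_q$ we have $|Q_+|\geq c\rho/(n\rho')\geq2$.

\medskip\noindent\emph{Step 4: the coefficients.} On each $D$ let $b=\db\log\lambda$. This form is negligible and $\db$-closed, and (\ref{mult}) gives
\be\label{eqD}
\db f_E=b\,(f_E-v)\ .
\ee
It vanishes on $D_0$ unless $-\frac12\leq t\leq-\frac14$, and on $D_q$ unless $\rho'\leq|\xi|\leq2\rho'$. Therefore the forms
$$
b^1=\chi(4|\eta|/\rho')\,b\ ,\qquad b^2=\chi(16|\eta|/\rho')\,b
$$
have compact support in $D$. We extend them by zero and put $a^i=\db f_E-b^if_E$.

On $D\cap\{|\eta|<\rho'/16\}$ we have $b^i=b$, so $a^i=-bv$ by (\ref{eqD}). Outside the cores $\db f_E$ is negligible by (\ref{additive}), and $f_E$ is tame wherever $b^i\neq0$. Thus $a^i$ extends smoothly across all poles and is negligible near $S$.

We check (iii). Outside the sets $D$ both $b^i$ vanish locally, and on $D\cap\{|\eta|<\rho'/16\}$ both equal $b$. This is case $(\alpha)$. At the other points of $D$ we have (\ref{large}). There, either $|\eta|<\rho'/4$ and $b^1=b$ locally, or $|\eta|>\rho'/8$ and $b^2=0$ locally. This is case $(\beta)$, and (d) is proved.

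\medskip\noindent\emph{Step 5: the energy.} By (\ref{additive}) and (\ref{mult}), near every point of $S$ we have $f_E=v+\lambda H$ with
$$
|v|\leq2\mu\ ,\qquad|\lambda-1|\leq\tfrac12\ ,\qquad|dv|+|d\lambda|\leq1\ .
$$
Here $H$ is one of at most seven rational functions. Hence $f_E$ is a smooth map into $\CP^1$ away from their finitely many points of indeterminacy, and $|\nabla f_E|\leq C(1+|\nabla H|)$.

Each $H$ has degree at most $Cn^6$ in $\xi$ and at most $C(n^6+m)$ in $\zeta$. The energy of a rational function of one variable is a fixed multiple of its degree. The tube $T$ is the product of a disc of area at most $C\rho^2$ and an annulus of area at most $C\rho R$. By Fubini's theorem,
$$
\int_T(1+|\nabla H|^2)\leq Cn^6\rho R+C(n^6+m)\rho^2\leq Cn^6\rho R=Cn^{-4}R\ .
$$
This gives (c) and completes the proof of the lemma.

\subsection{Proof of proposition \ref{block}}

Take $R_0<\varepsilon/4$ small, and then $n_0$ large. Put $n_{k+1}=n_k^2$ and $\rho_k=n_k^{-10}$, and let
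$$
f_0=\chi(|z_1|/\rho_0)\,\one_{\{|z_2|<R_0\}}\,\frac{e^{-n_0}}{z_1}\ .
$$
This is $\sigma_E$ on the tube of an end of order $n_0$, with $(\xi,\zeta)=(z_1,z_2)$, $R=R_0$ and $r=e^{-n_0}$. The tube lies in $B_{\varepsilon/2}$, and we call this end the generation $0$.

Given $f_k$ and the ends of generation $k$, apply lemma \ref{step} to each of these ends and replace $\sigma_E$ by $f_E$. This defines $f_{k+1}$ and the ends of generation $k+1$, which have order $n_{k+1}$.

Let $K_k$ be the union of the tubes of generation $k$. Then $\overline{K_{k+1}}\subset K_k$, so $Z=\bigcap K_k$ is compact. Near every point outside $Z$ the sequence $f_k$ is eventually constant, and we let $f$ be its limit. Thus $f=f_0$ near $\C^2\setminus K_0$, and $f=f_{k+1}$ near $K_k\setminus K_{k+1}$.

By (b) and induction, the radii of generation $k$ have sum at most $n_k^2$. So $K_k$ is covered by $Cn_k^2/\rho_k$ balls of radius $C\rho_k$. Since $n_k^2\rho_k\to0$, we get $\Haus^2(Z)=0$.

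By (c), $f$ is a smooth map into $\CP^1$ outside a closed set $\Sigma$, which is the union of $Z$ and a countable set. Moreover
$$
\int_{\C^2\setminus\Sigma}|\nabla f|^2\leq CR_0^2+C\sum_{k\geq0}n_k^{-2}\leq\varepsilon
$$
for suitable $R_0$ and $n_0$. As $\Haus^3(\Sigma)=0$, almost every real line parallel to a coordinate axis misses $\Sigma$. Hence $f\in W^{1,2}_{\rm loc}(\C^2,\CP^1)$. Let $G$ be the set of points of $\C^2\setminus\Sigma$ where $f$ is finite. It is open and has full measure.

Outside $K_0$ we take $b^i=0$ and $a^i=\db f_0$, extended smoothly across the pole. This form is negligible. On $K_k\setminus K_{k+1}$ we take the forms given by (d). These definitions fit together smoothly on $\C^2\setminus Z$, because near the boundaries of the tubes $b^i=0$ and $a^i=\db f$.

On $K_k\setminus K_{k+1}$ the derivatives of order $j$ of $a^i$ and $b^i$ are at most $C_j/n_k$. So these forms and all their derivatives tend to zero at $Z$, and their extensions by zero are smooth on $\C^2$. For $n_0$ large their $C^l$-norms are at most $\varepsilon$. This proves (i), (ii) and (iii).

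Finally, $f=e^{-n_0}/z_1$ on $\{|z_1|<\rho_0,\ |z_2|<R_0/2\}$. This gives (iv) once $e^{-n_0}/\rho_0<\varepsilon$.

\section{Proof of theorem \ref{main}: the general construction}\label{general}

\subsection{Almost complex structures on $X\times\CP^3$}

A \emph{potential} is a smooth $(0,1)$-form $h=\sum_jh_j(z,x)\,d\bar z_j$ on $X$, depending smoothly on $x\in\C^4\setminus\{0\}$, such that $h(z,cx)=|c|^2h(z,x)$ for all $c\in\C^*$. Its $C^l$-norms are taken on $X\times S^7$. We put
$$
A_h=\Big(\frac{\partial h}{\partial\bar x_0},\ldots,\frac{\partial h}{\partial\bar x_3}\Big)\ ,
$$
so that $A_h(z,cx)=cA_h(z,x)$. For example, if $Y$ is a matrix of $(0,1)$-forms and $h=\langle Yx,x\rangle=\sum_\alpha(Yx)_\alpha\bar x_\alpha$, then $A_h=Yx$.

On $X\times(\C^4\setminus\{0\})$ consider the almost complex structure whose $(0,1)$-vectors are spanned by
\be\label{frame}
\frac\partial{\partial\bar x_\alpha}\qquad\text{and}\qquad V_j=\frac\partial{\partial\bar z_j}+\sum_\alpha\frac{\partial h_j}{\partial\bar x_\alpha}\frac\partial{\partial x_\alpha}\ .
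\ee
It descends to an almost complex structure $J_h$ on $N=X\times\CP^3$, which is the product structure for $h=0$. A graph $z\mapsto(z,[x(z)])$ is $J_h$-holomorphic wherever
\be\label{lift}
\db x=A_h(z,x)\ .
\ee

The next definition records how much integrability is needed for an insertion. A line in $\CP^3$ always means a complex projective line.

\begin{defn}
Let $h$ be a potential and $U:X\to\CP^3$ a map. A point $z_0\in X$ is free for $(h,U)$ if there are
\begin{itemize}
\item a neighborhood $B$ of $z_0$ and a smooth map $g:B\to GL_4(\C)$,
\item a line $L\subset\CP^3$ and a point $q\in L$,
\item an open set $O\subset\CP^3$ containing a line which meets $L\setminus\{q\}$,
\end{itemize}
such that $U=gq$ on $B$ and
\be\label{free}
A_h(z,g(z)y)=\db g(z)\,y\qquad\text{for all }z\in B\text{ and }[y]\in L\cup O\ .
\ee
The pair $(h,U)$ is admissible if $U\in W^{1,2}(X,\CP^3)$ and almost every point is free.
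\end{defn}

Near a free point $U$ has the smooth lift $x=ge_0$, where $[e_0]=q$, and this lift solves (\ref{lift}). So the graph of an admissible $U$ is weakly $J_h$-holomorphic. If $h=0$ and $U$ is constant, then every point is free, with $g=\mathrm{Id}$ and $O=\CP^3$.

\subsection{Inserting the model}

\begin{lemma}\label{insert}
Let $(h,U)$ be admissible, let $z_0$ be free, and let $l\in\mathbf N$ and $\delta>0$. There is an admissible pair $(h',U')$, equal to $(h,U)$ outside $B_\delta(z_0)$, such that
$$
\|h'-h\|_{C^l}+\|U'-U\|_{W^{1,2}}<\delta\ .
$$
Moreover, there are non-empty open sets $W^+,W^-\subset B_\delta(z_0)$ such that
$$
\dist\big(U'(z),U'(z')\big)>\diam\CP^3-\delta\qquad\text{for all }z\in W^+,\ z'\in W^-\ .
$$
\end{lemma}

\noindent\textbf{Proof:}\\
Let $B,g,L,q,O$ be as in the definition. We may assume that $B\subset B_\delta(z_0)$ is a holomorphic coordinate ball centered at $z_0$. Let $\Lambda\subset O$ be a line through a point $p\in L\setminus\{q\}$.

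\medskip\noindent\emph{Step 1: choice of lines.} All lines close to $\Lambda$ lie in $O$. Choose $p_1,p_2$ close to a point of $\Lambda\setminus\{p\}$, so that $q,p,p_1,p_2$ are projectively independent and the lines $pp_1$ and $pp_2$ lie in $O$. Joining $p_1$ and $p_2$ to two generic points near $p$, we obtain disjoint lines $\Lambda_1,\Lambda_2\subset O$ with $p_i\in\Lambda_i$.

Take open sets $O_i$ with $\Lambda_i\subset O_i\subset O$, and a smooth $\kappa_0:\CP^3\to[0,1]$ which equals $1$ on $O_1$ and $0$ on $O_2$. Let $e_0,e_1,e_2,e_3$ be a basis of $\C^4$ representing $q,p,p_1,p_2$, and write $y=\sum y_\alpha e_\alpha$. Since $[e_0+we_1]\to p$ as $w\to\infty$, there is $M\geq1$ such that
\be\label{M}
\text{the line through $[e_0+we_1]$ and $p_i$ lies in $O$ for $|w|>M$ and $i=1,2$.}
\ee

\medskip\noindent\emph{Step 2: the new pair.} Apply proposition \ref{block} with this $M$, with $l$, and with a small $\varepsilon$. Define matrices of $(0,1)$-forms and a function $\kappa$ by
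$$
Y_0^iy=(a^iy_0+b^iy_1)\,e_1\ ,\qquad Y^i=gY^i_0g^{-1}\ ,\qquad\kappa(z,x)=\kappa_0([g(z)^{-1}x])\ .
$$
On $B$ we put
$$
U'=g\,[e_0+fe_1]\ ,\qquad h'=h+\kappa\langle Y^1x,x\rangle+(1-\kappa)\langle Y^2x,x\rangle\ ,
$$
with $U'=gp$ where $f=\infty$. Outside $B$ we change nothing.

Then $h'$ is a potential. The map $U'$ is the composition of $z\mapsto(z,f(z))$ with a smooth map $B\times\CP^1\to\CP^3$ which does not depend on $\varepsilon$. By (i), $h'\to h$ in $C^l$ and $U'\to U$ in $W^{1,2}$ as $\varepsilon\to0$.

Every point of a line is at distance $\diam\CP^3$ from some other point of that line. So we can fix $w_\pm\in\C\setminus\{0\}$, independently of $\varepsilon$, such that the two points $g(z_0)[e_0+w_\pm e_1]$ are at this distance. For small $\varepsilon$, property (iv) and the continuity of $g$ give the sets $W^\pm$.

\medskip\noindent\emph{Step 3: admissibility.} Free points of $(h,U)$ outside the compact set where changes were made remain free. It is therefore enough to show that every $z_*\in B\cap G$ is free for $(h',U')$.

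Differentiating $h'$ gives
$$
A_{h'}-A_h=\kappa Y^1x+(1-\kappa)Y^2x+\langle(Y^1-Y^2)x,x\rangle\frac{\partial\kappa}{\partial\bar x}\ .
$$
Together with (\ref{free}), this shows that
\be\label{newA}
A_{h'}(z,gy)=(\db g)\,y+gY^i_0y
\ee
whenever $[y]\in O_i$, and also whenever $[y]\in L\cup O$ and $Y_0^1y=Y_0^2y$. By (\ref{CR}) we have on $G$
\be\label{diff}
(Y_0^1-Y_0^2)\,y=(b^1-b^2)(y_1-fy_0)\,e_1\ .
\ee

By (iii) there is an $i$ with $\db b^i=0$ near $z_*$. Dolbeault's lemma gives a smooth $\varphi$ with $b^i=\db\varphi$ near $z_*$. Define $k(z)\in GL_4(\C)$ by
$$
ke_0=e_0+fe_1\ ,\qquad ke_1=e^\varphi e_1\ ,\qquad ke_2=e_2\ ,\qquad ke_3=e_3\ .
$$
By (\ref{CR}) we have $\db k=Y_0^ik$. Put $g'=gk$. Then $U'=g'q$. If (\ref{newA}) holds at the vector $k(z)y$, then
\be\label{newfree}
A_{h'}(z,g'y)=(\db g)ky+g(\db k)y=(\db g')\,y\ .
\ee
It remains to find a line $L'$ and an open set $O'$ on which this applies.

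In case $(\alpha)$ we have $Y_0^1=Y_0^2$ near $z_*$, so (\ref{newA}) holds on all of $L\cup O$. The maps $k(z)$ preserve $L$ and fix $p$. Take $L'=L$, and let $O'$ be a small neighborhood of the line $k(z_*)^{-1}\Lambda$, which passes through $p$. For $z$ near $z_*$ we have $k(z)O'\subset O$. So (\ref{newfree}) holds on $L'\cup O'$.

In case $(\beta)$ let $L'$ be the line $qp_i$. Then $k(z)L'$ is the line through $[e_0+f(z)e_1]$ and $p_i$. It lies in $O$ by (\ref{M}). It also lies in the plane $y_1=f(z)y_0$, on which $Y_0^1y=Y_0^2y$ by (\ref{diff}). So (\ref{newfree}) holds on $L'$. Let $O'$ be a small neighborhood of the line $k(z_*)^{-1}\Lambda_i$, which passes through $p_i\in L'\setminus\{q\}$. For $z$ near $z_*$ we have $k(z)O'\subset O_i$, so (\ref{newfree}) holds on $O'$ too.

In both cases $z_*$ is free, and the lemma is proved.

\subsection{Passing to the limit}

Fix $l_0\in\mathbf N$ and $\delta_0>0$, and let $X_1,X_2,\ldots$ be a base of non-empty open subsets of $X$. We start with $h_0=0$ and a constant $U_0$. From here on the subscript $k$ on $h$ and $U$ denotes the stage of the construction.

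Given an admissible pair $(h_{k-1},U_{k-1})$, choose a free point $z^k\in X_k$ and apply lemma \ref{insert} with $l=l_0+k$ and $\delta=\delta_k$. This gives $(h_k,U_k)$ and sets $W_k^\pm$. We take $\delta_k\leq2^{-k}\delta_0$ so small that the ball $B^k=B_{\delta_k}(z^k)$ lies in $X_k$ and
\be\label{volume}
\vol(B^k)\leq2^{-k}\vol(W_j^\pm)\qquad\text{for all }j<k\text{ and both signs.}
\ee

Then $h_k$ converges in $C^\infty$ to a potential $h$ with $\|h\|_{C^{l_0}}\leq\delta_0$, and $U_k$ converges strongly in $W^{1,2}$ to a map $U$. Along a subsequence $U_k$ and $dU_k$ converge almost everywhere. Hence $u=(\mathrm{id},U)$ is weakly $J_h$-holomorphic.

By (\ref{volume}), $U=U_j$ on at least half of $W_j^+$ and on at least half of $W_j^-$. So the essential oscillation of $U$ on $X_j$ is at least $\diam\CP^3-\delta_j$. Every non-empty open set contains $X_j$ for infinitely many $j$. The essential oscillation of $U$ on it is therefore $\diam\CP^3$.

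For suitable $l_0$ and $\delta_0$, the structure $J_h$ is as close to the product structure as we wish. In particular it is tamed by the product K\"ahler form. It remains to replace taming by compatibility.

\subsection{The symplectic form}

We use the coupling form of the potential (compare \cite{MS}). On $X\times(\C^4\setminus\{0\})$ the $1$-form
$$
\gamma=\frac1{|x|^2}\Big(\sum_\alpha\bar x_\alpha\big(dx_\alpha-(A_h)_\alpha\big)+\bar h\Big)
$$
annihilates the vectors (\ref{frame}), so it has type $(1,0)$. Euler's identity $\sum\bar x_\alpha\,\partial h/\partial\bar x_\alpha=h$ gives $\gamma=\partial_x\log|x|^2-(h-\bar h)/|x|^2$. Hence
$$
\Omega_h=\omega_X-i\,d\gamma=\omega_X+\omega_{FS}+i\,d\Big(\frac{h-\bar h}{|x|^2}\Big)
$$
is a closed real $2$-form on $N$. Here $\omega_{FS}=i\partial\db\log|x|^2$ is the Fubini--Study form. For small $h$, the form $\Omega_h$ is close to the product form and tames $J_h$.

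We compute the $(0,2)$-part of $\Omega_h$ with respect to $J_h$. The form $\omega_X$ has type $(1,1)$, and $d\gamma(V,V')=-\gamma([V,V'])$ for $(0,1)$-vector fields $V,V'$. The fields $\partial/\partial\bar x_\beta$ commute. Differentiating Euler's identity gives, for each coefficient $h_j$ of $h$,
$$
\gamma\Big(\Big[\frac\partial{\partial\bar x_\beta},V_j\Big]\Big)=\frac1{|x|^2}\sum_\alpha\bar x_\alpha\frac{\partial^2h_j}{\partial\bar x_\alpha\partial\bar x_\beta}=0\ .
$$
Therefore, in local coordinates on $X$,
$$
\Omega_h^{0,2}=F_h\,d\bar z_1\wedge d\bar z_2\ ,
$$
where the function $F_h$ depends continuously on $h$ in the $C^2$-norm.

Near a free point of $(h_k,U_k)$, the graph of $U_k$ has a holomorphic lift. The pull-back of $\gamma$ by this lift is a $(1,0)$-form on the complex manifold $X$, so its differential has no $(0,2)$-part. Thus $F_{h_k}(z,U_k(z))=0$ almost everywhere. In the limit we get $F_h(z,U(z))=0$ almost everywhere. As $\Omega_h$ is real, it is $J_h$-invariant at the point $u(z)$ for almost every $z$.

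Put $\Omega=\Omega_h$, and let $(\cdot,\cdot)$ be the Riemannian metric obtained by symmetrizing $\Omega(\cdot,J_h\cdot)$. Define $I$ by $\Omega(\cdot,\cdot)=(I\cdot,\cdot)$, and set
$$
J=I(-I^2)^{-1/2}\ .
$$
This is a smooth almost complex structure compatible with $\Omega$, and $(J,\Omega)$ tends to the product structure in $C^\infty$ as $h\to0$. At points where $\Omega$ is $J_h$-invariant we have $I=J_h$, and so $J=J_h$. Hence $J(u(z))=J_h(u(z))$ for almost every $z$. The map $u$ is therefore weakly $J$-holomorphic, and theorem \ref{main} is proved.\\

\noindent\textbf{Remark:}\\
The energy of $U$ is at most $\delta_0^2$, so it can be made arbitrarily small. If the $X_k$ are taken to be a base of a given open set $D\subset X$, the same proof gives a solution for which $U$ is constant outside $D$ and discontinuous at every point of $D$.

\section{Proofs of corollary \ref{harm} and theorem \ref{tangent}}\label{last}

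\subsection{Proof of corollary \ref{harm}}

A weakly holomorphic map between almost K\"ahler manifolds is weakly harmonic, and it is stationary if it is locally approximable \cite{CR}. By the theorem of Evans \cite{Ev} and Bethuel \cite{Be}, a stationary harmonic map from a $4$-dimensional domain into a closed manifold is smooth outside a closed set of zero $\Haus^2$-measure. Since $u$ is discontinuous everywhere, it is neither stationary nor locally approximable on any open set.

\subsection{Proof of theorem \ref{tangent}}

We regard $u$ as a map into Euclidean space. By theorem \ref{main} there is $\theta>0$ such that its essential oscillation exceeds $4\theta$ on every non-empty open set. Write $\bar u(z,r)$ for the mean of $u$ on $B_r(z)$, and put
$$
e(z,r)=\frac1{r^2}\int_{B_r(z)}|\nabla u|^2\ .
$$
Let $G_k$ be the set of $z\in X$ for which there are radii $r,r'<1/k$ with
$$
e(z,r)<\tfrac1k\ ,\qquad e(z,r')<\tfrac1k\ ,\qquad|\bar u(z,r)-\bar u(z,r')|>\theta\ .
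$$
This set is open. We show that it is dense.

Let $z'$ be a Lebesgue point of both $u$ and $|\nabla u|^2$. Such points are dense, and at them $e(z',r)=O(r^2)$. So there is $r<1/k$ such that
$$
e(z,r)<\tfrac1k\qquad\text{and}\qquad|\bar u(z,r)-u(z')|<\tfrac\theta2
$$
for $z=z'$, and hence for all $z$ in a small neighborhood of $z'$. Every such neighborhood contains a Lebesgue point $z''$ of $u$ and $|\nabla u|^2$ with $|u(z'')-u(z')|>2\theta$. For small $r'$ we have $e(z'',r')<1/k$ and $|\bar u(z'',r')-u(z'')|<\theta/2$. Thus $z''\in G_k$, and $G_k$ is dense.

By Baire's theorem $\bigcap G_k$ is a dense $G_\delta$-set. At any of its points we obtain radii $r_k,r_k'\to0$ along which the energies of the rescaled maps tend to zero, while their means stay more than $\theta$ apart. By Poincar\'e's inequality, subsequences of the two sequences of rescaled maps converge strongly in $W^{1,2}(B_1)$ to two different constants. This proves theorem \ref{tangent}.

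\end{document}
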